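\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\HH}{{\mathcal H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{definition}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition*}{Definition}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{One-skeleta, theta functions and Pontryagin classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petrie conjectured that a homotopy $\CC P^n$ with a non-trivial smooth
circle action has the Pontryagin classes of $\CC P^n$. Dessai and Wilking
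proved this for effective actions of tori of rank greater than $(n+2)/4$.
In this article we show that, if the fixed points are isolated, rank $22$
suffices in every dimension, and that rank $11\log n+44$ suffices with no
hypothesis on the fixed points. The conjecture for the circle itself
remains open.
\end{abstract}

\maketitle

\section*{\bf Introduction}

Let $M$ be a closed smooth $2n$-manifold with
$H^*(M;\ZZ)=\ZZ[x]/(x^{n+1})$, $\deg x=2$, and let $G$ be a torus of rank
$r$ acting smoothly and effectively on $M$. We will call $M$
\emph{standard} if its total Pontryagin class is $(1+x^2)^{n+1}$. For every
$n\geq3$, surgery produces infinitely many non-standard manifolds homotopy
equivalent to $\CC P^n$. In 1972 Petrie \cite{Pe1} conjectured that no
non-standard homotopy $\CC P^n$ admits a non-trivial circle action.

The conjecture is known for $n\leq4$ (\cite{Dej}, \cite{Ja}), for actions
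with at most four fixed components (see \cite{Ma}), and under a hypothesis
on an invariant stably complex structure (\cite{Ha}). For tori, Petrie
\cite{Pe2} treated the case $r=n$. The best general result known to us is
that of Dessai and Wilking \cite{DW}: a homotopy $\CC P^n$ is standard if
$2n<8r-4$. This leaves the following question: \emph{Does the amount of
symmetry needed have to grow with the dimension?} For isolated fixed points
we will show that it does not.

\begin{main}\label{th:A}
Suppose that every component of $M^G$ has real dimension at most $2k$. If
$r\geq 9k+22$, then $M$ is standard. In particular, $M$ is standard if
$M^G$ is finite and $r\geq22$.
\end{main}

For arbitrary fixed sets we replace the linear bound by a logarithmic one.
(Logarithms are natural.)

\begin{main}\label{th:B}
If $r\geq 11\log n+44$, then $M$ is standard.
\end{main}

These theorems fall short of the full conjecture, which is the case $r=1$.

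Our approach resembles the method of Guillemin and Zara \cite{GZ}, who
replace an action by a labeled graph, and a cohomology class by a family of
functions at the vertices which satisfy congruences along the edges. For
the complete graph, which is the one-skeleton of $\CC P^n$, they show by
interpolation that such a family is the list of values of a single
polynomial. We similarly interpolate the family which compares the weights of
$M$ with those of a linear action, using theta functions in place of
polynomials. The interpolating function defines a divisor, $Z$, in an
abelian variety of dimension $r+1$. This divisor meets the subvarieties
attached to the vertices only along edges at which the action fails to be
linear. A curved component of $Z$ would force such edges to be abundant.
On the other hand, each of them lies on a line containing at least four
vertices, and in high rank such lines are scarce.

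This article has three chapters. In the first we construct $Z$, and deduce
that for $r\geq2$ it suffices to determine $p_1(M)$. The use of elliptic
genera for such a reduction is due to Dessai \cite{Des} and
Dessai--Wilking \cite{DW}. The holomorphy argument is that of
Bott--Taubes \cite{BT} and Liu \cite{Li}, and the geometric language comes
from equivariant elliptic cohomology \cite{Ro}. In the second chapter we
study the components of $Z$. Counting linear subvarieties by means of a
Hessian is a classical device, used for hyperplane arrangements by Pereira
and Yuzvinsky \cite{PY}, and our estimate for collinear vertices is akin to
the fractional Sylvester--Gallai theorems of \cite{BDWY}. The third chapter
contains the proofs of Theorems \ref{th:A} and \ref{th:B}. The second of
these adapts P\'olya's argument on integer-valued functions \cite{Po} and a
divisibility argument of Atiyah and Todd \cite{AT}.

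We assume from now on that $r\geq2$.

\section{\bf Actions on cohomology projective spaces}

\subsection{\bf The linear model}

The action lifts to the line bundle $\LL$ with first Chern class $x$
(\cite{HY}), and we also write $x$ for the equivariant Chern class. We
regard weights as linear functions of $z\in\fg_\CC$. By
\cite[Ch.~VII, \S5]{Br}, each component, $F_i$, of $M^G$ has cohomology
ring $\ZZ[x]/(x^{n_i})$, and $\sum n_i=n+1$. The weight, $a_i$, of $\LL$
over $F_i$ will be called a \emph{vertex}. By the Leray--Hirsch and
localization theorems the vertices are distinct and
\[
H_G^*(M)=\ZZ[x,z]/(P),\qquad P=\prod_j (x-a_j)^{n_j}.
\]
A class on $F_i$ is thus a function of $(x,z)$ taken modulo
$(x-a_i(z))^{n_i}$. We will call such an object a \emph{jet} at $a_i$.

Orient $M$ and $F_i$ by the top powers of $x$. The equivariant class dual
to $F_i$ has degree $n+1-n_i$ as a polynomial and vanishes on the other
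components. It is therefore a multiple of $\prod_{j\neq i}(x-a_j)^{n_j}$,
and pairing with $x^{n_i-1}$ shows that the multiple is $1$. Hence the
normal bundle, $\nu_i$, satisfies
\begin{equation}\label{eq:euler}
e(\nu_i)=\prod_{j\neq i}(x-a_j)^{n_j},\qquad
\int_{F_i}\frac{f}{e(\nu_i)}=\Res_{x=a_i}\frac{f\,dx}{P}.
\end{equation}
Let $W_i$ be the multiset of weights of $\nu_i$, each defined up to sign.
Restricting \eqref{eq:euler} to a point gives
\begin{equation}\label{eq:product}
\prod_{\alpha\in W_i}\alpha=\pm\prod_{j\neq i}(a_j-a_i)^{n_j}.
\end{equation}
Since the action is effective, $W_i$ spans $\fg^*$. Thus $r\leq n$, and the
vertices span $\fg^*$ affinely.

For $2l\leq n$, the sum of the $2l$-th powers of the equivariant Pontryagin
roots of $TM$ is represented by a unique homogeneous polynomial,
$s_l(x,z)$. Put
\[
q_l=\sum_j n_j(x-a_j)^{2l}-s_l,\qquad \delta_l=q_l(1,0).
\]
Then $M$ is standard if and only if all the $\delta_l$ vanish. We write $q$
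for the quadratic form $q_1$. The Wu formula gives $w_2(M)=(n+1)x$, and
$p_1\equiv w_2^2$ mod $2$ holds equivariantly. So $q$ is congruent mod $2$
to the square of a linear form in $z$. It follows that $\delta_1$ is even
and that $q$ is an integer combination of squares of integral linear forms.

\subsection{\bf Interpolation}

For an even function $\phi$ with $\phi(0)=1$, let $\phi(TM)$ be the
associated equivariant multiplicative class, and let
\[
[\phi]=\frac{\prod_j\phi(x-a_j)^{n_j}}{\phi(TM)}.
\]
We regard $[\phi]$ as a family of jets, one at each vertex, depending
meromorphically on $z$. Let $S(y)=\sinh(y/2)/(y/2)$, so that
$\hat A(TM)=1/S(TM)$. The following is essentially due to Petrie
\cite{Pe1}.

\begin{lemma}\label{lem:K}
For $V\in K_G(M)\otimes\CC$ there is a polynomial in $e^x$ of degree at
most $n$, whose coefficients are entire functions of $z$, which has the
jets $[S]\ch V$. Moreover, the non-equivariant class $[S]\in H^*(M;\QQ)$ is
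a polynomial in $e^x-1$ with integer coefficients.
\end{lemma}

\begin{proof}
Put $H=e^x$. For generic $z$ let $R(H)$ be the Hermite interpolation
polynomial of these jets at the nodes $e^{a_j}$. The manifold $M$ has a
spin$^c$ structure with determinant $\LL^{n+1}$, to which a finite cover of
$G$ lifts. By the fixed point formula \cite{AS} and \eqref{eq:euler}, the
character of the index of the Dirac operator twisted by
$V\otimes\LL^{l-n}$ is, up to a nowhere vanishing entire factor,
\[
\sum_i\Res_{H=e^{a_i}}\frac{H^lR(H)\,dH}{\prod_j(H-e^{a_j})^{n_j}}.
\]
So these sums are entire in $z$. For $l\geq0$ they are the coefficients of
the expansion of $R/\prod_j(H-e^{a_j})^{n_j}$ at $H=\infty$. Hence the
coefficients of $R$ are entire. Non-equivariantly, the same formula with
$V=1$ says that $\Res_{H=1}H^l[S]\,dH/(H-1)^{n+1}$ is an integer for all
$l$, which is the second assertion.
\end{proof}

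\subsection{\bf The theta function of an action}

Fix a lattice $\Lambda\subset\CC$ such that $E=\CC/\Lambda$ has no complex
multiplication and none of the Eisenstein series $G_{2l}(\Lambda)$,
$l\geq2$, vanishes. This excludes only countably many curves. The
Weierstrass function $\sigma$ satisfies
\[
\sigma(y+\lambda)=\epsilon(\lambda)e^{\eta(\lambda)(y+\lambda/2)}\sigma(y),
\qquad\lambda\in\Lambda,
\]
where $\eta$ is additive, and $\epsilon(\lambda)$ is $1$ on $2\Lambda$ and
$-1$ elsewhere.

Let $\ZZ_G\subset\fg$ be the lattice dual to the weight lattice, let
$g=r+1$, and let
\[
\A=E\otimes(\ZZ\oplus\ZZ_G)\simeq E^g.
\]
The universal cover of $\A$ has coordinates $u=(x,z)$. The equation
$x=a_i(z)$ defines a connected abelian subvariety, $T_i\simeq
E\otimes\ZZ_G$, of codimension one. Let $X$ be the divisor $\sum n_iT_i$.

The N\'eron--Severi classes of $\A$ are quadratic forms on
$\RR\oplus\fg$, the divisor of $\sigma(\chi)$ having class $\chi^2$ for
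every integral linear form $\chi$. Writing $q=\sum c_l\chi_l^2$, we get
from $\prod\sigma(\chi_l)^{c_l}$ a line bundle, $L_q$, of class $q$. Its
sections are the functions which satisfy
\begin{equation}\label{eq:law}
\Psi(u+\lambda v)=\epsilon(\lambda)^{q(v)}
e^{\eta(\lambda)(q(v,u)+\lambda q(v)/2)}\,\Psi(u)
\end{equation}
for $v\in\ZZ\oplus\ZZ_G$ and $\lambda\in\Lambda$. Here $q(\cdot,\cdot)$ is
the bilinear form with $q(v,v)=q(v)$.

Let $\psi_i$ be the jet of $[\sigma(y)/y]$ at $a_i$.

\begin{theorem}\label{th:theta}
There is a holomorphic section, $\Psi$, of $L_q$ which has the jet $\psi_i$
at $a_i$ for every $i$.
\end{theorem}

\begin{proof}
We will show that the jets define a section of $L_q$ over the scheme $X$,
and then extend this section to $\A$.

\emph{Step 1: periodicity.} By \eqref{eq:euler}, the denominators $y$ which
come from roots of non-zero weight cancel. So $\psi_i$ is a factor
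independent of $z$, for $x-a_i(z)$ fixed, times a product
$\prod\sigma(y_l+\alpha_l(z))^{\pm1}$. Here the $\alpha_l$ are weights and
the $y_l$ are formal roots on $F_i$. The jet of $q$ is
$\sum\pm(y_l+\alpha_l(z))^2$ plus a term independent of $z$. Hence, for
$\gamma\in\ZZ_G$ and $v=(a_i(\gamma),\gamma)$,
\[
q(v)=\sum\pm\alpha_l(\gamma)^2,\qquad
q(v,u)=\sum\pm\alpha_l(\gamma)(y_l+\alpha_l(z)).
\]
Since $\epsilon(h\lambda)=\epsilon(\lambda)^{h^2}$ for $h\in\ZZ$, the jet
$\psi_i$ obeys \eqref{eq:law} for these $v$. Using \eqref{eq:law} with
$v=(1,0)$, we transport it to a jet, $\psi_{i,\lambda}$, along each
hyperplane $x=a_i(z)+\lambda$. The resulting family obeys \eqref{eq:law}
for all $v$.

\emph{Step 2: real points.} Let $\omega$ be a primitive element of
$\Lambda$ and $z_0\in\omega\fg$. We claim that there is a function,
holomorphic for all $x$ and all $z$ near $z_0$, which has the jets
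$\psi_{i,\lambda}$ for all $i$ and all $\lambda\in\ZZ\omega$. After
rescaling we can assume that $\omega=2\pi\sqrt{-1}$. Then
\[
\frac{\sigma(y)}y=e^{cy^2}S(y)U(y),\qquad
U(y)=\prod_{l\geq1}\frac{(1-p^le^y)(1-p^le^{-y})}{(1-p^l)^2},
\]
with $|p|<1$ and $c=\eta(\omega)/2\omega$. The class $1/U(TM)$ is a power
series in $p$ whose coefficients are Chern characters of elements of
$K_G(M)$, and this series converges uniformly for $z$ near $z_0$. Apply
Lemma \ref{lem:K} to the partial sums. The interpolation polynomials are
holomorphic, and they converge locally uniformly off a hypersurface. By
Cauchy's formula they converge on a whole neighborhood of $z_0$. Multiply
the limit by $e^{cq}\prod_jU(x-a_j)^{n_j}$. The product has the jets
$\psi_i$, and, since $\delta_1$ is even, it obeys \eqref{eq:law} under
$x\to x+\omega$. This proves the claim.

\emph{Step 3: all points.} Let $I$ be the finite set of hyperplanes
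$x=a_i(z)+\lambda$ through a point $(x_0,z_0)$, and let $R_I$ be the
Hermite interpolation polynomial, in $x$, of their jets. Its coefficients
are meromorphic in $z$. They can have poles only along hyperplanes
\[
B=\{z;\ \beta(z)=\mu\},
\]
with $\beta$ a non-zero weight and $\mu\in\QQ\Lambda$. Fix such a $B$, and
divide $I$ into clusters of hyperplanes which coincide over $B$. By the
Chinese remainder theorem, it suffices to show that $R_{I'}$ has no pole
along $B$ for each cluster $I'$.

Choose a primitive $\omega$ with $\mu\in\QQ\omega$. The constants $\lambda$
which occur in $I'$ differ by elements of $\QQ\mu\cap\Lambda\subset
\ZZ\omega$. After a translation in $x$, which multiplies the jets by a
common unit, we can assume that they lie in $\ZZ\omega$. Now $B$ contains a
point of $\omega\fg$, and near this point Step 2 and Weierstrass division
show that $R_{I'}$ is holomorphic. So it has no pole along $B$. Thus every
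$R_I$ is holomorphic, and the jets define a section of $L_q|_X$.

\emph{Step 4: extension.} The class of $L_q(-X)$ is $-s_1$. On the
hyperplane $x=a_i(z)$ this form is $-\sum_{\alpha\in W_i}\alpha^2$, which
is negative definite. So it has at least $r\geq2$ negative eigenvalues. A
line bundle on a complex torus whose Hermitian form has $s$ negative
eigenvalues has no cohomology in degrees less than $s$
(\cite[Theorem 3.4.5]{BL}). Therefore $H^1(\A,L_q(-X))=0$, and the section
extends.
\end{proof}

Since $\Psi(0)=1$, the zeros of $\Psi$ form an effective divisor, $Z$, of
class $q$. In particular $q$ is positive semi-definite.

\subsection{\bf The first Pontryagin class}

\begin{theorem}\label{th:p1}
If $\delta_1=0$, then $M$ is standard.
\end{theorem}

\begin{proof}
Since $q$ is semi-definite and $q(1,0)=0$, the vector $(1,0)$ is in the
kernel of $q$. By \eqref{eq:law}, $\Psi$ is doubly periodic in $x$, hence
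independent of $x$. Restriction to $M^G$ is injective on completed
equivariant cohomology, so $[\sigma(y)/y]=\Psi(z)$ there. Setting $z=0$
gives $[\sigma(y)/y]=1$ in $H^*(M;\CC)$. But
\[
\log\frac{\sigma(y)}y=-\sum_{l\geq2}\frac{G_{2l}(\Lambda)}{2l}\,y^{2l},
\]
and none of these coefficients vanishes. So $\delta_l=0$ for $l\geq2$.
\end{proof}

\section{\bf The divisor of an action}

\subsection{\bf Exotic lines}

The restriction of $\Psi$ to $T_i$ is
\[
\pm\prod_{j\neq i}\sigma(a_j-a_i)^{n_j}\Big/\prod_{\alpha\in W_i}\sigma(\alpha).
\]
So $T_i$ is not contained in $Z$, and every component of $Z\cap T_i$ is a
coset
\begin{equation}\label{eq:coset}
C=\{u\in T_i;\ \beta(z)=\zeta\},
\end{equation}
with $\beta$ a primitive weight and $\zeta\in E$ of finite order $d$. The
intersection multiplicity of $Z$ and $T_i$ along $C$ is
\begin{equation}\label{eq:e}
e_i(\beta,d)=\sum_{j\neq i,\ a_j-a_i\in\ZZ d\beta}n_j\ -\
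\#\{\alpha\in W_i;\ \alpha\in\ZZ d\beta\}.
\end{equation}
Note that $C\subset T_j$ if and only if $a_j-a_i\in\ZZ d\beta$.

\begin{lemma}[cf.\ \cite{Pe1}]\label{lem:e}
The numbers $e_i(\beta,d)$ are non-negative, and they vanish if $d$ is $1$
or a prime power. Every weight in $W_i$ divides some difference $a_j-a_i$,
$j\neq i$.
\end{lemma}

\begin{proof}
Non-negativity holds because $\Psi$ is holomorphic, and it implies the last
assertion. Unique factorization in \eqref{eq:product} gives
$e_i(\beta,1)=0$. Comparing the powers of a prime $p$ on the two sides
gives $\sum_\beta\sum_{l\geq1}e_i(\beta,p^l)=0$, so each term is zero.
\end{proof}

\begin{definition*}
A vertex $a_i$ is \emph{exotic} on the line $a_i+\RR\beta$ if
$e_i(\beta,d)>0$ for some $d$. The largest such $d$ is its \emph{reach} on
this line. Distances on the line are measured in units of $\beta$.
\end{definition*}

\begin{lemma}\label{lem:reach}
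Let $a_i$ be exotic on a line, with reach $R$. Then this line contains an
exotic vertex at distance $R$ from $a_i$, whose reach is at least $R$. It
also contains a vertex, other than $a_i$, at distance less than $R/2$ from
$a_i$.
\end{lemma}

\begin{proof}
List the distances from $a_i$ to the other vertices on the line, with
multiplicities $n_j$. List also the lengths of the weights in
$W_i\cap\ZZ\beta$. By Lemma \ref{lem:e} the two lists have the same size
and the same product. Delete their common entries, and call the remaining
lists $D$ and $W$.

Since $e_i(\beta,d)=0$ for $d>R$, downward induction shows that neither
list has an entry greater than $R$. Then $e_i(\beta,R)>0$ shows that
$R\in D$. Let $a_j$ be a vertex at distance $R$. A coset \eqref{eq:coset}
of order $R$ lies in $Z\cap T_j$, so $e_j(\beta,R)>0$.

If $w\in W$, then $e_i(\beta,w)\geq0$ implies that $w$ divides an entry of
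$D$. It divides this entry properly, so $w\leq R/2$. The geometric mean of
$D$ is therefore at most $R/2$. Since $R\in D$, some entry of $D$ is less
than $R/2$.
\end{proof}

\subsection{\bf Flat components}

We will call a component of $Z$ \emph{flat} if it is a translate of an
abelian subvariety, and \emph{curved} otherwise.

\begin{theorem}\label{th:flat}
Every flat component of $Z$ is defined by an equation in $z$ alone. Every
curved component is ample.
\end{theorem}

\begin{proof}
A flat component has an equation $\chi=\zeta$, where $\zeta\in E$ and
$\chi=\kappa x+c(z)$ is a primitive integral form. Suppose that
$\kappa\neq0$. The restriction of $\chi$ to $T_i$ is the weight
$\chi_i=\kappa a_i+c$. Fix a norm on $\fg^*$, choose $i$ so that
$\|\chi_i\|$ is maximal, and write $\chi_i=h\beta$ with $\beta$ primitive
and $h\geq1$.

Every solution of $h\zeta'=\zeta$ gives a component $\beta=\zeta'$ of
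$Z\cap T_i$. So $\zeta$ has finite order, $d$. If $d\leq2$, we can choose
$\zeta'$ of order $1$ or a power of $2$, contrary to Lemma \ref{lem:e}.
Thus $d\geq3$. We can also choose $\zeta'$ of order $hd$, and then
\eqref{eq:e} shows that some $a_j-a_i$ is a non-zero multiple of $d\chi_i$.
This is impossible, because
\[
\|a_j-a_i\|=\|\chi_j-\chi_i\|/|\kappa|\leq2\|\chi_i\|.
\]

Now let $Y$ be a curved component, and let $K$ be the identity component of
its stabilizer. Suppose that $K\neq0$. The intersection of all the $T_i$ is
finite, so some $T_i$ does not contain $K$. This $T_i$ maps onto $\A/K$.
Therefore some component of $Y\cap T_i$ maps onto $Y/K$. That component is
a coset, so $Y/K$ is a coset and $Y$ is flat, a contradiction. Hence $Y$
has finite stabilizer, and an effective divisor with finite stabilizer is
ample.
\end{proof}

\subsection{\bf The Gauss map}

The linear forms $v_i=x-a_i$ span $(\RR\oplus\fg)^*$. Give this space the
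inner product for which
\begin{equation}\label{eq:iso}
\sum_i v_i\otimes v_i=\mathrm{Id}.
\end{equation}
Quadratic forms then become symmetric operators, and the reduced divisor
$X_0=\sum T_i$ is ample, with class $\mathrm{Id}$. Define the \emph{degree}
of a cycle of codimension two by intersecting it with $X_0^{g-2}$.
Intersection numbers on $E^g$ are mixed discriminants. So we can scale the
degree by a positive constant in such a way that, for divisors of classes
$q'$ and $q''$,
\begin{equation}\label{eq:deg}
\deg(q'\cdot q'')=\tr q'\,\tr q''-\tr(q'q'').
\end{equation}
In particular $\deg(T_i\cdot T_j)=|v_i\wedge v_j|^2$.

Let $Z'=\sum h_sZ_s$ be the curved part of $Z$, with its multiplicities.
For each component, $C$, of $Z'\cap X_0$, let
\begin{enumerate}
\item $t_C$ be the number of $T_i$'s which contain $C$;
\item $m_C$ be the multiplicity of $Z'$ along $C$;
\item $\iota_C$ be the intersection multiplicity of $Z'$ and $X_0$ along
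$C$.
\end{enumerate}
Then $t_C\geq2$ by \eqref{eq:e}, and $\iota_C\geq m_Ct_C$. Put
\[
A_C=m_C^2+\iota_C-m_Ct_C>0.
\]

\begin{theorem}\label{th:gauss}
If $g>3$, then
\[
\sum_C A_C\deg C\leq\frac{g+1}{g-3}\,\deg(Z'\cdot Z').
\]
\end{theorem}

\begin{proof}
Let $f_s$ be a theta function defining $Z_s$, and let $f=\prod f_s^{h_s}$.
In linear coordinates, consider the bordered Hessian
\[
\HH_s=\det\begin{pmatrix}\partial^2f_s&\partial f_s\\
(\partial f_s)^t&0\end{pmatrix}.
\]
If $f_s$ is multiplied by a unit, then $\HH_s|_{Z_s}$ is multiplied by the
$(g+1)$-st power of this unit. So $\HH_s$ is a section of
$\mathcal O((g+1)Z_s)$ over $Z_s$. It is not identically zero, because the
Gauss map of an irreducible ample divisor is dominant
(\cite[Proposition 4.4.2]{BL}). Thus
\[
D_s=\frac{h_s}{g+1}\operatorname{div}\HH_s+\sum_{s'\neq s}h_{s'}Z_{s'}|_{Z_s}
\]
is an effective $\QQ$-divisor on $Z_s$ which represents $Z'|_{Z_s}$, and
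$\sum h_sD_s$ represents $Z'\cdot Z'$. It suffices to show that $C$ occurs
in this cycle with multiplicity at least $\frac{g-3}{g+1}A_C$.

We compute this multiplicity in a two-dimensional linear slice, transverse
to $C$ at a very general point. The $T_i$'s through $C$ meet the slice in
$t_C$ distinct lines. Let $b$ be a branch of the curve cut out by $Z_s$,
and let $\mu$ be its multiplicity. The intersection number of $b$ with
these lines is $\mu$, with at most one exception. Let $\lambda\geq\mu$ be
the largest of these intersection numbers. Summing over all branches of all
the $Z_s$, with weights $h_s$, we have
\begin{equation}\label{eq:sums}
\sum h_s\mu=m_C,\qquad \sum h_s(\lambda-\mu)=\iota_C-m_Ct_C.
\end{equation}

Choose linear coordinates $(y_1,y_2,w)$ as follows: $w$ is constant on the
slice, and $y_1$, $y_2$ are equations of two of the $T_i$'s through $C$,
vanishing on $b$ to orders $\mu$ and $\lambda$. Expand a holomorphic germ
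in monomials $y_1^ly_2^{l'}$ whose coefficients are functions of $w$. Let
$\nu$ of the germ be the least value of $l\mu+l'\lambda$ for which the
coefficient is not identically zero. Then $\nu$ is a valuation, and it
bounds the order of vanishing on $b$ from below. There are finitely many
choices of $(y_1,y_2)$. So we can assume that every such coefficient of $f$
or $f_s$ which is not identically zero is non-zero on our slice.

Since $f$ vanishes on $b$, its terms of lowest value must cancel on $b$.
There are therefore at least two of them, and one involves $y_2$. Every
term of $f$ has total degree at least $m_C$. Applying the same reasoning to
$f_s$, we get
\[
\nu(f)\geq m_C\mu+\lambda-\mu,\qquad \nu(f_s)\geq\lambda\geq\mu.
\]

Differentiation in $w$ does not lower $\nu$. Differentiation in $y_1$ or
$y_2$ lowers it by at most $\mu$ or $\lambda$, respectively. Each term of
$\HH_s$ is a product of $g+1$ derivatives of $f_s$, involving
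$\partial/\partial y_1$ twice and $\partial/\partial y_2$ twice in all.
Hence
\[
\nu(\HH_s)\geq(g+1)\nu(f_s)-2\mu-2\lambda\geq(g-3)\nu(f_s).
\]
The order of $D_s$ on $b$ is therefore at least
\[
\frac{g-3}{g+1}\,\nu(f)\geq\frac{g-3}{g+1}\,(m_C\mu+\lambda-\mu).
\]
Summing over the branches and using \eqref{eq:sums} completes the proof.
\end{proof}

\subsection{\bf A Sylvester--Gallai inequality}

Write $i\sim j$ if $i\neq j$ and both $a_i$ and $a_j$ are exotic on the
line which joins them.

\begin{theorem}\label{th:SG}
The sum over ordered pairs satisfies
\[
\sum_{i\sim j}|v_i\wedge v_j|^2\leq9g.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:iso}, $\sum_{i,j}\langle v_i,v_j\rangle^2=g$. So it suffices
to show, for each line, that
\begin{equation}\label{eq:line}
\sum_{i\sim j}|v_i\wedge v_j|^2\leq9\sum_{i\neq j}\langle v_i,v_j\rangle^2,
\end{equation}
where both sums are over the vertices on this line. The corresponding
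$v_i$'s lie on an affine line which misses the origin. After scaling, we
can write them in orthonormal coordinates as $v_i=(1,b_i)$. We will measure
distances and reaches in the coordinate $b$.

We can assume that the line has exotic vertices, and then it has at least
two. Let $D>0$ be the largest value of $|b_i|$ among them. By Lemma
\ref{lem:reach}, every reach is at most $2D$. Let $I$ be the set of all
vertices on the line with $|b_i|<2D$, and let $t=\#I$. We need two facts
about $I$.

First, $t\geq4$. Indeed, let $R$ be the largest reach. By Lemma
\ref{lem:reach} there are two exotic vertices at distance $R$, both of
reach $R$, and each has another vertex at distance less than $R/2$. These
four vertices are distinct and belong to $I$.

Second, the two largest values of $|b_i|$, $i\in I$, are within a factor of
$3$ of each other. This is clear if the largest exceeds $D$. Otherwise, let
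$a_j$ be exotic with, say, $b_j=D$, and let $R'$ be its reach. There is an
exotic vertex at $D-R'$. If $|D-R'|\geq D/3$ we are done. If not, then
$R'<4D/3$, and Lemma \ref{lem:reach} gives another vertex between $D/3$ and
$5D/3$.

Put $\Sigma_l=\sum_{i\in I}b_i^l$. For the two largest terms of $\Sigma_2$,
the sum of their squares is at most $0.82$ times the square of their sum,
by the second fact. Adding smaller terms preserves this inequality, so
$\Sigma_4\leq0.82\,\Sigma_2^2$. Summing over unordered pairs in $I$, we get
\[
\sum|v_i\wedge v_j|^2=t\Sigma_2-\Sigma_1^2\leq t\Sigma_2
\]
and
\begin{align*}
\sum\langle v_i,v_j\rangle^2
&=\binom t2+\Sigma_1^2-\Sigma_2+\frac{\Sigma_2^2-\Sigma_4}2\\
&\geq\binom t2-\Sigma_2+0.09\,\Sigma_2^2
\ \geq\ \Big(0.6\sqrt{\tbinom t2}-1\Big)\Sigma_2.
\end{align*}
For $t\geq4$ we have $\binom t2\geq3t^2/8$ and $1\leq t/4$. So the last
coefficient is at least $(0.6\sqrt{3/8}-1/4)\,t>t/9$. This proves
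\eqref{eq:line}.
\end{proof}

\section{\bf Applications}

\subsection{\bf Fixed sets of bounded dimension}

We can now prove Theorem \ref{th:A}. Put $N=k+1$, so that $n_i\leq N$ for
all $i$ and $g\geq9(N+1)+5$.

\begin{lemma}\label{lem:local}
For every $C$ we have $\iota_C^2\leq(N+1)\,t_C(t_C-1)\,A_C$.
\end{lemma}

\begin{proof}
Drop the subscripts and put $p=t(t-1)$. By \eqref{eq:e},
$mt\leq\iota\leq Np$. The function
\[
\iota\longmapsto\iota^2-(N+1)\,p\,\big(\iota-m(t-m)\big)
\]
is convex, so it suffices to check that it is non-positive at the two ends
of this interval. At $\iota=mt$ this follows from $t^2\leq2p$. At
$\iota=Np$ it follows from $m(t-m)\leq t^2/4\leq p/2$ and
$(N+1)(N-\frac12)\geq N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
Suppose that $Z'\neq0$. Let $q'$ be its class and let $\tau=\tr q'$, which
is positive. By \eqref{eq:deg} and the inequality $\tr q'^2\geq\tau^2/g$,
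\[
\sum_C\iota_C\deg C=\deg(X_0\cdot Z')=(g-1)\tau,\qquad
\deg(Z'\cdot Z')\leq\frac{g-1}g\,\tau^2.
\]
If $C$ lies in $T_i$ and in $T_j$, with $i\neq j$, then $i\sim j$ and $C$
is a component of $T_i\cap T_j$. So, by Theorem \ref{th:SG},
\[
\sum_Ct_C(t_C-1)\deg C\leq\sum_{i\sim j}|v_i\wedge v_j|^2\leq9g.
\]
Lemma \ref{lem:local}, the Cauchy--Schwarz inequality and Theorem
\ref{th:gauss} now give
\[
(g-1)^2\tau^2\leq9(N+1)g\cdot\frac{g+1}{g-3}\cdot\frac{g-1}g\,\tau^2,
\]
that is, $(g-1)(g-3)\leq9(N+1)(g+1)$. Since $(g-1)(g-3)>(g+1)(g-5)$, this
contradicts $g-5\geq9(N+1)$.

Hence all the components of $Z$ are flat. By Theorem \ref{th:flat}, the
class $q$ of $Z$ does not involve $x$. So $\delta_1=0$, and $M$ is standard
by Theorem \ref{th:p1}.
\end{proof}

\subsection{\bf Arbitrary fixed sets}

In this section we prove Theorem \ref{th:B}. Let $J=\lfloor r/2\rfloor$, so
that
\begin{equation}\label{eq:J}
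2J\leq n,\qquad J\geq5.5\log n+21.5.
\end{equation}
We will first bound the numbers $\delta_l$, by projecting the vertices onto
a line in such a way that some of them are evenly spread.

\begin{lemma}\label{lem:walk}
For $0\leq l\leq r$ there is an affine function on $\fg^*$ whose values at
the vertices lie in $[-1,l+1]$ and include $0,1,\dots,l$.
\end{lemma}

\begin{proof}
For $l=0$ take the zero function. Suppose that $f$ works for some $l<r$.
Choose vertices at which it takes the values $0,\dots,l$, and a non-zero
affine function, $h$, which vanishes at these $l+1$ points. Then $h$ is
non-zero at some vertex. Increase $t$ from $0$ until $f+th$ first takes the
value $-1$ or $l+1$ at a vertex. Then $f+th+1$ or $f+th$, respectively,
works for $l+1$.
\end{proof}

\begin{lemma}\label{lem:size}
Let $\rho=3.65$. For $1\leq l\leq J$ we have $|\delta_l|\leq6n\rho^{2l}$.
\end{lemma}

\begin{proof}
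Apply Lemma \ref{lem:walk} with $2l$ in place of $l$, and let $\xi\in\fg$
be the linear part of the resulting function. The coefficient of $x^{2l}$
in $q_l(x,\xi)$ is $\delta_l$, and
\[
q_l(a_i(\xi),\xi)=\sum_{j\neq i}n_j\,(a_j-a_i)(\xi)^{2l}
-\sum_{\alpha\in W_i}\alpha(\xi)^{2l}.
\]
Each of these sums has at most $n$ terms, counted with multiplicity, and
the terms are non-negative. By Lemma \ref{lem:e}, at the vertex where our
function takes the value $h$, every term is at most
$\max(h+1,2l+1-h)^{2l}$. Take the $2l$-th finite difference, and use
$y^{2l}/(2l)!\leq3^y/(\log3)^{2l}$ for $y\geq0$. We get
\[
|\delta_l|\leq\frac n{(\log3)^{2l}}\sum_{h=0}^{2l}\binom{2l}h
\big(3^{h+1}+3^{2l+1-h}\big)=6n\Big(\frac4{\log3}\Big)^{2l}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:three}
There are integers $c_1,c_2,c_3$ such that
\[
\delta_l=c_1+2^{2l}c_2+3^{2l}c_3,\qquad 1\leq l\leq J.
\]
Moreover $c_2$, $c_3$ and $c=c_1+c_2+c_3$ are less than $1000n$ in absolute
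value.
\end{lemma}

\begin{proof}
On the span of $u^2,\dots,u^{2J}$ define a linear functional and a norm by
\[
L(u^{2l})=\delta_l,\qquad
\Big\|\sum f_lu^{2l}\Big\|=\sum|f_l|\rho^{2l}.
\]
Then $|L(f)|\leq6n\|f\|$. Put $w=e^x+e^{-x}-2$. One has
\[
e^{ux}+e^{-ux}-2=\sum_{j\geq1}Q_j(u)w^j,\qquad
Q_j(u)=\frac2{(2j)!}\prod_{h=0}^{j-1}(u^2-h^2).
\]
So $L(Q_j)$ is the coefficient of $w^j$ in the Chern character of
\[
(n+1)(\LL+\LL^{-1})-2-TM\otimes\CC.
\]
The image of $K(M)$ under $\ch$ consists of the integer polynomials in
$y=e^x-1$, and $w^j$ is such a polynomial with lowest term $y^{2j}$. By
induction on $j$, the numbers $L(Q_j)$ are integers.

The norms of $Q_1,\dots,Q_4$ are less than $13.33$, $16$, $9.2$ and $4$.
For $j\geq4$ we have $\|Q_{j+1}\|<\|Q_j\|/3$. With $\vartheta=(\rho/4)^2$,
it follows that $\|Q_j\|\leq4\vartheta^{j-4}$ for $j\geq4$.

We claim that $L(Q_j)=0$ for $4\leq j\leq J$. Assume this for all larger
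$j$. The polynomial $(u^{2(J-j)}-j^{2(J-j)})Q_j$ lies in the span of
$Q_{j+1},\dots,Q_J$, so $L$ annihilates it. Hence
\[
|L(Q_j)|\leq6n\|Q_j\|(\rho/j)^{2(J-j)}\leq24\,n\,\vartheta^{J-4}.
\]
Since $-\log\vartheta>0.183$, this is less than $1$ by \eqref{eq:J}. This
proves the claim.

Thus $L(f)=c_1f(1)+c_2f(2)+c_3f(3)$, where
\[
c_3=L(Q_3),\quad c_2=L(Q_2)-6L(Q_3),\quad c=L(Q_1)-3L(Q_2)+10L(Q_3).
\]
The bounds follow from those on $\|Q_1\|$, $\|Q_2\|$ and $\|Q_3\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
By Lemma \ref{lem:K}, the non-equivariant class $[S]$ is an integer
polynomial in $y=e^x-1$ with constant term $1$. So $d\log[S]/dx$ has
integer coefficients in $y$ in all degrees less than $2J$. By Lemma
\ref{lem:three},
\[
\log[S]\equiv\sum_{h=1}^3c_h\log S(hx)\pmod{x^{2J+1}}.
\]
Differentiating, we find that the coefficients of $y,y^2,\dots,y^{2J-1}$ in
\begin{equation}\label{eq:series}
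c\Big(\frac1y-\frac1{\log(1+y)}\Big)-\frac{c_2}{y+2}
-\frac{c_3\,(y+3)}{y^2+3y+3}
\end{equation}
are integers. We examine them at the primes $5$, $3$ and $2$ in turn.

Put $y=5^{1/4}Y$. Then $\log(1+y)/y$ has $5$-adically integral coefficients
and reduces to $1+Y^4$ modulo $5^{1/4}$. Hence the coefficient of
$y^{4j-1}$ in $1/\log(1+y)$ has $5$-adic valuation $-j$. The last two terms
of \eqref{eq:series} are $5$-integral, so $5^{\lfloor J/2\rfloor}$ divides
$c$. By \eqref{eq:J} this power exceeds $1000n$. Therefore $c=0$.

Next put $y=\sqrt3\,Y$. Then $\sqrt3\,(y+3)/(y^2+3y+3)$ has $3$-adically
integral coefficients and reduces to $Y/(1+Y^2)$. Hence the coefficient of
$y^{2J-1}$ in $(y+3)/(y^2+3y+3)$ has $3$-adic valuation $-J$. So $3^J$
divides $c_3$, and $c_3=0$.

The remaining term of \eqref{eq:series} shows that $2^{2J}$ divides $c_2$,
so $c_2=0$. Thus $c_1=0$ as well, and $\delta_1=0$. By Theorem
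\ref{th:p1}, $M$ is standard.
\end{proof}

\begin{remarks*}
\begin{enumerate}
\item Under the hypotheses of either theorem, $\Psi$ is a function of $z$
alone, so the numbers $e_i(\beta,d)$ do not depend on $i$. By M\"obius
inversion, the isotropy representations of $M$ differ from those of the
linear model by one and the same virtual real representation.
\item By Theorem \ref{th:B}, a compact Lie group which acts smoothly and
effectively on a non-standard $M$ has dimension $O((\log n)^2)$.
\item For $r=1$ the group $H^1(\A,L_q(-X))$ need not vanish, and all the
vertices are collinear. Neither the construction of $Z$ nor Theorem
\ref{th:SG} is then of any use.
\end{enumerate}
\end{remarks*}

\end{document}
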